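\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[hmargin=2.5cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
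\newcommand{\cO}{\mathcal O}
\newcommand{\sR}{\mathsf R}
\newcommand{\db}{\bar\partial}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ess}{\mathrm{ess}}

\title{Operator solutions of projective equations and the Hodge filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the link of the cone over a smooth projective variety $Y$ of dimension at least two. We show that an essentially normal tuple with essential spectrum $X$ has a compact perturbation that commutes and satisfies the equations of $Y$ modulo the Schatten class $\cS_p$ if and only if $p$ exceeds an integer determined by the position of its Brown--Douglas--Fillmore class in the Hodge filtration. It follows that the Hodge conjecture for $Y$ is equivalent to a problem of removing trace class errors from operator solutions.
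\end{abstract}

\maketitle

\section{Introduction}

A homogeneous quotient of the Drury--Arveson space is a solution of a system of polynomial equations by commuting operators. The Arveson--Douglas conjecture, recently proved by Bruce and Dor-On \cite{BD} and by Ding, Fang and Tang \cite{DFT1}, says that every such solution is essentially normal. It therefore has a class in the odd $K$-homology of the link of the variety, and Douglas's aim was to build an index theory for varieties from these classes \cite{Do}. In this paper we begin with an arbitrary class, and ask how accurately a tuple in that class can satisfy the equations. For smooth projective varieties we give a complete answer on the scale of Schatten classes.

Throughout, $Y\subseteq\mathbb P^{d-1}$ is a connected smooth projective variety of dimension $m\ge2$. Let $I\subseteq\C[z_1,\ldots,z_d]$ be its homogeneous ideal, and put
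\[
 A=\C[z_1,\ldots,z_d]/I,\qquad V=V(I),\qquad U=V\setminus\{0\},\qquad X=V\cap\partial\mathbb B_d .
\]
The link $X$ is a circle bundle $\pi\colon X\to Y$ and a deformation retract of $U$. We write $\cB$, $\cK$ and $\cS_p$, $0<p<\infty$, for the bounded, compact and Schatten $p$-class operators on a separable Hilbert space.

\begin{definition}
Let $\cJ$ be an ideal of $\cB$. A tuple $T=(T_1,\ldots,T_d)$ is a \emph{solution modulo $\cJ$} if $[T_i,T_j]\in\cJ$ for all $i,j$ and $f(T)\in\cJ$ for all $f\in I$. It is an \emph{exact solution} if this holds with $\cJ=0$.
\end{definition}

We call $T$ \emph{essentially normal} if all $[T_i,T_j]$ and $[T_i^*,T_j]$ are compact. Such tuples with essential spectrum $X$ are solutions modulo $\cK$. By the theorem of Brown, Douglas and Fillmore, they are classified up to unitary equivalence and compact perturbation by $K_1(X)$ \cite{BDF}. We denote by $[T]\in K^0(X)$ the Poincar\'e dual of the class of $T$. Its Chern character lies in $H^*(X,\Q)=H^*(U,\Q)$, and the complex cohomology of $U$ carries Deligne's Hodge filtration $F$ \cite{De}.

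\begin{definition}
The \emph{Hodge defect} $r(\alpha)$ of $\alpha\in K^0(X)$ is the least integer $r\ge0$ such that
\[
 \ch_k(\alpha)\in F^{k-r}H^{2k}(U,\C)\qquad\text{for every }k .
\]
\end{definition}

This number can be read on $Y$. The Gysin sequence and the hard Lefschetz theorem identify $H^{\mathrm{ev}}(X,\Q)$ with the sum of all the primitive cohomology groups of $Y$, of even and odd degree. If $\ell$ is the largest $|a-b|$ for which $\ch(\alpha)$ has a nonzero component of type $(a,b)$ there, then $r(\alpha)=\lfloor\ell/2\rfloor$. In particular, for $\beta\in K^0(Y)$ we have $r(\pi^*\beta)=0$ exactly when the primitive part of $\ch(\beta)$ consists of Hodge classes.

\begin{thmA}
Let $T$ be an essentially normal tuple with essential spectrum $X$, and let $p>0$. Then $T$ has a compact perturbation that is a solution modulo $\cS_p$ if and only if $p>r([T])$.
\end{thmA}

Every integer $r\ge1$ occurs as a threshold, on any smooth hypersurface of dimension $2r$ with a nonzero holomorphic $2r$-form. There is no threshold between $0$ and $1$: a tuple that can be corrected modulo the trace class can be corrected modulo each Schatten class.

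Exact solutions behave differently, since their classes come from algebraic vector bundles on $Y$. We deduce in Corollary~\ref{cor:hodge} that the Hodge conjecture for $Y$ is equivalent to the following statement: every essentially normal solution modulo the trace class, with essential spectrum $X$ and class in $\pi^*K^0(Y)$, has a finite multiple that is a compact perturbation of an exact solution. Koll\'ar's hypersurfaces show that the multiple is necessary. We do not prove the Hodge conjecture, and we do not treat singular $Y$.

Arveson formulated the essential normality problem and proved it for monomial submodules \cite{Ar}. For cones with an isolated singularity it was settled by Engli\v s and Eschmeier \cite{EE}. Douglas, Tang and Yu identified the resulting class for complete intersections \cite{DTY}, extending Boutet de Monvel's index theorem \cite{BdM}. After the homogeneous conjecture was proved, Ding, Fang and Tang removed the homogeneity assumption \cite{DFT2}. All these results start from an algebraic module, and so they concern exact solutions.

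Schatten class representatives of a prescribed extension were studied by Douglas and Voiculescu \cite{DV}, following Helton and Howe \cite{HH}, and this work was one source of Connes's cyclic cohomology \cite{Co}. There the mixed commutators are also required to be summable, and the obstruction depends on dimension. In Theorem~A the mixed commutators are only compact. This asymmetry allows the threshold to see the complex structure.

Two earlier lines of work are close to our proof. Wodzicki \cite{Wo} and Corti\~nas and Thom \cite{CT} showed that, after stabilization by an operator ideal, the difference between algebraic and topological $K$-theory is measured by cyclic homology over $\Q$. Bloch, Esnault and Kerz used cyclic homology to lift $K$-classes through nilpotent thickenings under a Hodge condition \cite{BEK}. The expectation that every Hodge class should come from an analytic form of $K$-theory is taken from Clausen's modified Hodge conjecture \cite{Cl}, which has an antecedent in Karoubi's multiplicative $K$-theory \cite{Ka}. We do not assume that conjecture.

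Necessity in Theorem~A is proved in Section~\ref{sec:trace}. A solution modulo $\cS_r$ gives a Fredholm complex of Hilbert bundles whose curvatures have $(0,2)$-part in $\cS_r$. A Chern form containing $r$ such factors has a trace, and Stokes' theorem then forces the corresponding component of the index to vanish.

Sufficiency takes two steps. In Section~\ref{sec:complexes} we realize a class of defect less than $p$ as the index of a sequence of operator-valued polynomials on $V$ that is a complex modulo $\cS_p$. In Section~\ref{sec:subspaces} we turn this complex into a single tuple. We couple it to the tangential Cauchy--Riemann complex of $X$, with Sobolev weights that make the square of the total differential $p$-summable. One differential then has a gap in its singular values, and the part of its range above the gap is invariant modulo $\cS_p$. Varying the weights gives a path of similarities along which the compressed tuple becomes normal in the Calkin algebra. A diagonal argument along this path produces an essentially normal solution.

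\section{Preliminaries}\label{sec:prelim}

We first extend the definition of $[T]$ to tuples that need not be essentially normal, in a form invariant under similarity. We compute it for graded modules, and then show that essential normality need only be achieved asymptotically. Unadorned tensor products of algebras are algebraic and over $\C$, except for $C^*$-algebras.

\subsection{The class of a solution}\label{subsec:class}

The \emph{Calkin category} consists of separable Hilbert spaces and bounded operators modulo compact operators. It is the category of finitely generated projective modules over $\cQ=\cB/\cK$. A finite sequence of operators $\delta$ is a \emph{Fredholm complex} if it is a contractible complex in this category. For a continuous family of such complexes, $\Ind$ denotes the index bundle of $\delta+\delta^*$ from the even to the odd terms. A solution modulo $\cK$ is an $A$-module in the Calkin category.

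The diagonal in $V\times U$ lies in the smooth locus, and $V\times U$ is quasi-affine. Its structure sheaf therefore has a finite resolution $\sR$ by algebraic vector bundles, all trivial except the last. For $\lambda\in U$, the restriction $\sR_\lambda$ is a projective resolution of the $A$-module $\C_\lambda$. It has the same support as the Koszul complex of $z-\lambda$ over $A$, so it lies in the thick subcategory generated by that complex \cite{Ne}. Hence $\sR_\lambda\otimes_AM$ is exact, or contractible, whenever the Koszul complex of $z-\lambda$ on $M$ is.

Let $M$ be a bounded complex of $A$-modules in the Calkin category, and suppose that $\sR_\lambda\otimes_AM$ is contractible for $\lambda$ outside a compact subset of $U$. The difference construction gives a class
\[
 [M]\in K_0(C_0(U)\otimes\cQ)\cong K_c^1(X\times\mathbb R)\cong K^0(X).
\]
This applies to every \emph{Fredholm} solution, meaning one whose Koszul complex at $0$ is Fredholm. The construction has the following standard properties.

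\begin{enumerate}
\item[(C1)] The class is invariant under isomorphism and additive on sequences that are termwise split exact in the Calkin category. It vanishes if $\sR_\lambda\otimes_AM$ is contractible for all $\lambda\in U$.
\item[(C2)] If the family $\sR_\lambda\otimes_AM$ is lifted to a sequence of maps of Hilbert bundles on $U$, then $[M]$ is its index on $tX$ for small $t$ minus its index on $tX$ for large $t$.
\item[(C3)] For an essentially normal tuple with essential spectrum in $X$, the class is the slant product of its extension with $[\sR]\in K_c^0(X\times U)$. Since $[\sR]$ is the Thom class of the diagonal, this is the Poincar\'e dual used in the introduction.
\end{enumerate}

\begin{lemma}\label{lem:graded}
Let $E$ be a finitely generated graded $A$-module. Let $\overline E=\bigoplus E_n$ be an orthogonal Hilbert space completion on which $z$ is bounded and Fredholm. For small $\lambda\in U$, the map $\sR_\lambda\otimes_AE\to\sR_\lambda\otimes_A\overline E$ is a quasi-isomorphism. If $E$ is locally free on $U$, then $[\overline E]$ is the class of the corresponding bundle.
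\end{lemma}

\begin{proof}
Let $\partial_\lambda$ be the Koszul differential of $z-\lambda$. The Green operator gives a bounded homotopy $\kappa$, lowering the degree in $E$ by one, such that $1-\partial_0\kappa-\kappa\partial_0$ has range in the Koszul complex of $E$. On the Koszul complex of $\overline E/E$ we then have $\partial_\lambda\kappa+\kappa\partial_\lambda=1-b_\lambda$, where $b_\lambda$ lowers degrees and has norm $O(|\lambda|)$. For small $\lambda$, the operator $1-b_\lambda$ is invertible for both $\overline E$ and $E$. Thus the Koszul complex of $\overline E/E$ is exact, and so is $\sR_\lambda\otimes_A\overline E/E$. The last assertion follows from (C2), as $\sR_\lambda\otimes_A\overline E$ is exact for large $\lambda$.
\end{proof}

\subsection{Asymptotic normality}

Let $q(T)$ be the row whose entries are the $[T_i^*,T_j]$ and $\sum_jT_j^*T_j-1$. For a commuting tuple in a $C^*$-algebra, the Koszul Laplacian differs from $1$ by $O(\|q(T)\|)$. Hence a solution with $\|q(T)\|_{\ess}$ small is Fredholm. The next proof uses the device of Connes and Higson \cite{CH}.

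\begin{lemma}\label{lem:diagonal}
Let $T$ be a solution modulo $\cS_p$. Suppose that $(g_t)_{t\ge0}$ is a norm continuous path of invertible operators with $\|q(g_tTg_t^{-1})\|_{\ess}\to0$. Then there is an essentially normal solution $T'$ modulo $\cS_p$, with essential spectrum in $X$, such that $[T']=[T]$.
\end{lemma}

\begin{proof}
We may assume that $\|q(g_tTg_t^{-1})\|_{\ess}<2^{-k}$ for $t\ge k$. We construct tuples $T^{(k)}$, similar to $T$ and congruent to $g_kTg_k^{-1}$ modulo $\cK$, starting with $T^{(0)}=g_0Tg_0^{-1}$.

Given $T^{(k)}$, choose a compact row $c$ with $\|q(T^{(k)})-c\|<2^{-k}$. Approximate $s\mapsto g_{k+s}g_k^{-1}$ by a piecewise linear path of invertibles $\gamma(s)=\sum_lf_l(s)\gamma_l$ with the same endpoints, so closely that $\|q(\gamma(s)T^{(k)}\gamma(s)^{-1})\|_{\ess}<2^{-k}$ on $[0,1]$. Let $\mathcal A$ be the $C^*$-algebra generated by $\cK$, $T^{(k)}$ and the $\gamma_l$. Let $(u_\nu)$ be an approximate unit of $\cK$ that is quasicentral for $\mathcal A$. Then $f\otimes a\mapsto(f(1-u_\nu)a)_\nu$ defines a $*$-homomorphism
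\[
 \Phi\colon C([0,1],\mathcal A)\longrightarrow\ell^\infty(\cB)/c_0(\cB).
\]
It annihilates the $\cK$-valued functions that vanish at $0$. Therefore
\[
 \|\Phi(F)\|\le\max\Bigl(\|F(0)\|,\ \sup_s\|F(s)\|_{\ess}\Bigr).
\]
Put $G_\nu=\sum_lf_l(1-u_\nu)\gamma_l$. For large $\nu$ these operators are invertible with uniformly bounded inverses. They are congruent to $\gamma(1)$ modulo $\cK$, and $G_\nu^{\pm1}\to1$ $*$-strongly. Taking $F=q(\gamma T^{(k)}\gamma^{-1})-c$ shows that $\|q(G_\nu T^{(k)}G_\nu^{-1})-c\|<2^{-k}$ for large $\nu$.

Fix finitely many noncommutative polynomials $f$ that present $A$. Each $G_\nu f(T^{(k)})G_\nu^{-1}$ tends to $f(T^{(k)})$ in $\cS_p$. We may thus choose $T^{(k+1)}=G_\nu T^{(k)}G_\nu^{-1}$, with $\nu=\nu(k)$ so large that $T^{(k)}$ is $*$-strongly Cauchy and each $f(T^{(k)})$ is Cauchy in $\cS_p$. Also $\|q(T^{(k+1)})-q(T^{(k)})\|<2^{1-k}$, so the tuples are uniformly bounded. Their limit $T'$ is a solution modulo $\cS_p$. The row $q(T')$ is the norm limit of $q(T^{(k)})$, and hence is compact.

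A tail of the sequence, together with $T'$, defines a homomorphism from $A$ to the corona algebra of $C(\mathbb N\cup\{\infty\})\otimes\cK$, in which $q$ is as small as we wish. Subsection~\ref{subsec:class} applies to this algebra and gives a class in $K^0(X\times(\mathbb N\cup\{\infty\}))$. Its restrictions to the copies of $X$ are eventually constant. Thus $[T']=[T^{(k)}]=[T]$.
\end{proof}

\section{The trace obstruction}\label{sec:trace}

This section proves the necessity of the Hodge condition. No summability of the mixed commutators is available, so we use only those components of the Chern forms in which the errors in the equations occur sufficiently often.

Fix integers $r,k\ge1$. On smooth Hilbert bundles over $U$, write $\equiv$ for congruence modulo smooth $\cS_r$-valued forms. A connection $\nabla$ with curvature $\Theta$ is \emph{admissible} if $\Theta^{0,2}\equiv0$. An \emph{admissible complex} is a finite sequence of bundles $E_i$ with admissible connections and smooth maps $\delta\colon E_i\to E_{i+1}$ such that $\delta^2\equiv0$ and $\nabla^{0,1}\delta\equiv0$.

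\begin{lemma}\label{lem:chernweil}
Let $\eta$ be a closed $(2m+1-2k)$-form on $U$, all of whose components have holomorphic degree at least $m+1-k+r$. For an admissible connection, $\eta\wedge\Theta^k$ is trace class and its trace is closed. If an admissible complex is Fredholm on $tX$, then
\begin{equation}\label{eq:chernweil}
 \sum_i(-1)^i\int_{tX}\tr(\eta\wedge\Theta_i^k)=k!\,(-2\pi\sqrt{-1})^k\int_{tX}\eta\wedge\ch_k(\Ind).
\end{equation}
\end{lemma}

\begin{proof}
Since $\dim U=m+1$, every nonzero term of $\eta\wedge\Theta^k$ contains at least $r$ factors $\Theta^{0,2}$. It is therefore trace class, and the trace is closed by the Bianchi identity.

Suppose that $\nabla$ is changed to $\nabla+a$, where $a^{0,1}\equiv0$ and $a^{1,0}$ is arbitrary. The connections $\nabla+sa$ are admissible, and the same count shows that the forms $\eta\wedge\Theta_s^j\,a\,\Theta_s^{k-1-j}$ are trace class. The transgression formula then shows that $\tr(\eta\wedge\Theta^k)$ changes by an exact form.

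We prove \eqref{eq:chernweil} by induction on the number of terms, working near $tX$. A Fredholm complex with one term has finite rank, and the formula is classical. Otherwise, let $\delta\colon E_{l-1}\to E_l$ be the last map. Adding to $E_{l-1}$ a trivial bundle of finite rank with the trivial connection, we can make $\delta$ surjective. This changes neither side, because $k\ge1$. Split $E_{l-1}=Z\oplus E_l$ with $Z=\ker\delta$. The condition $\nabla^{0,1}\delta\equiv0$ says that, after a change of the kind just considered, the connection on $E_{l-1}$ preserves $Z$ and induces the given connection on $E_l$. Its curvature is then triangular, and its trace is the sum of those for $Z$ and $E_l$. The $E_l$-component of the preceding map is $\delta^2\equiv0$. Discarding that component leaves a shorter admissible complex ending in $Z$, with the same index.
\end{proof}

\begin{proposition}\label{prop:necessity}
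If $T$ is a Fredholm solution modulo $\cS_r$, then $r([T])<r$.
\end{proposition}

\begin{proof}
Extend the coefficients of $\sR$ to $A\otimes C^\infty(U)$. Each term is then the range of an idempotent matrix $e(z,\lambda)$, polynomial in $z$ and smooth in $\lambda$. The operator $\db$ in $\lambda$ is a flat $(0,1)$-connection on each term and commutes with the differentials. Substituting $T$ for $z$ preserves all these identities modulo $\cS_r$.

Since $I$ is homogeneous, $e(s)=e(sT,\lambda)$ is idempotent modulo $\cS_r$ for $0\le s\le1$. Solve $g'=[e',e]g$ with $g(0)=1$. Then $(g^{-1}eg)'\equiv0$, so $g(1)$ conjugates $e(1)$, modulo $\cS_r$, to the true idempotent $e(0,\lambda)\otimes1$. Transport the differentials and the $(0,1)$-connections to the ranges of these idempotents, and choose the $(1,0)$-parts arbitrarily. This lifts $\sR_\lambda\otimes_AT$ to an admissible complex on all of $U$.

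By Stokes' theorem, the left side of \eqref{eq:chernweil} is independent of $t$. Comparing small and large $t$ and using (C2) gives
\[
 \int_X\eta\wedge\ch_k[T]=0 .
\]
Every class in $F^{m+1-k+r}H^{2m+1-2k}(U)$ is represented by a form $\eta$ as in the lemma. The cup product into $H^{2m+1}(U)=\Q(-m-1)$ is a perfect pairing of mixed Hodge structures, so the annihilator of $F^{m+1-k+r}$ is $F^{k+1-r}$. Hence $\ch_k[T]\in F^{k-(r-1)}$ for all $k\ge1$. For $k=0$ this is automatic.
\end{proof}

\section{Polynomial complexes modulo Schatten classes}\label{sec:complexes}

We now realize a class of defect less than $p$ in algebraic $K$-theory with coefficients in $\cB/\cS_p$. For a large exponent this follows from Poincar\'e duality. The obstruction to lowering the exponent lies in cyclic homology over $\Q$, whereas the Hodge condition concerns cyclic homology over $\C$. Most of the section is needed to compare the two.

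We use nonconnective $K$-theory and the Hochschild, cyclic, negative cyclic and periodic theories $HH$, $HC$, $HN$ and $HP$, with a superscript for the ground field \cite{Lo}. For such a theory $E$ and a $\C$-algebra $R$, put
\[
 E(U;R)=\operatorname*{holim}_{\emptyset\ne J\subseteq\{1,\ldots,d\}}E\bigl(A[z_j^{-1}:j\in J]\otimes R\bigr).
\]
For an ideal $\cJ\subseteq R$, let $E(U;R:\cJ)$ be the fiber of $E(U;R)\to E(U;R/\cJ)$. We need the following results.

\begin{enumerate}
\item[(K1)] For a nilpotent ideal in a $\Q$-algebra, the Chern character $K\to HN^\Q$ is an isomorphism on relative groups, and relative $HP^\Q$ vanishes \cite{Go1,Go2}. Moreover, $HP^\Q$ satisfies excision \cite{CQ}. See also \cite[\S2]{CT}.
\item[(K2)] If $\cJ$ is flat as a right $R$-module, there is a spectral sequence converging to $HC_*(R:\cJ)$ whose initial terms in total degree $i$ are the coinvariants $HH_{i-2n+2}(R,\cJ^n)_{\Z/n}$, $n\ge1$ \cite{Qu}.
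\item[(K3)] The fiber of $K(A\otimes R)\to K(U;R)$ is the $K$-theory of the perfect $A\otimes R$-complexes that become exact on inverting any $z_j$ \cite{TT,Sc}.
\item[(K4)] We have $HP_0^\C(U)=\bigoplus_kH^{2k}(U,\C)$, and the map to $HC^\C_{-2-2r}(U)$ is the sum of the maps $H^{2k}(U,\C)\to\mathbb H^{2k}(U,\Omega^{<k-r})$ to truncated algebraic de Rham cohomology. This follows from the affine computation \cite[\S3.4]{Lo}. The $k$th map annihilates $F^{k-r}$.
\end{enumerate}

\subsection{Cyclic homology of Schatten classes}

Let $e$ be a projection of rank one. Vanishing results of the following kind go back to Wodzicki \cite{Wo}.

\begin{lemma}\label{lem:vanishing}
Let $r\ge0$ be an integer and $p>r$. For every unital $\C$-algebra $L$, the groups $HH_i(L\otimes\cB:L\otimes\cS_p)$ and $HC_i(L\otimes\cB:L\otimes\cS_p)$ vanish for $i<2r$, over $\Q$ and over $\C$. The map $HC_n^\C(U)\to HC_n^\C(U;\cB:\cS_p)$ induced by $e$ factors through the periodicity map to $HC^\C_{n-2r}(U)$.
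\end{lemma}

\begin{proof}
On $\ell^2$ of the set of binary words, let $v_0,v_1$ be the two shifts and let $x$ be multiplication by $2^{-\text{length}}$. Then $x\in\cS_s$ for every $s>1$, and $x-\frac12(v_0xv_0^*+v_1xv_1^*)$ is a projection of rank one. Hence $[e]=0$ in $HH_0(\cB,\cS_s)$. The external product with $[e]$ on $HH_*(L\otimes\cB,L\otimes\cS_s)$ is the map induced by the corner embedding $b\mapsto b\otimes e$, which is an isomorphism by Morita invariance. These groups therefore vanish for $s>1$.

Every finitely generated right ideal of $\cB$ is principal and projective, so $\cS_p$ is flat. Since $\cS_p^n=\cS_{p/n}$, the terms with $n\le r$ in (K2) vanish. This proves the assertion for $HC$, and Connes's exact sequence gives it for $HH$.

Let $M$ be the relative mixed complex of $(\cB,\cS_p)$ over $\C$. In the derived category of mixed complexes, the fiber of the periodicity map $\C\to\C[2r]$ is built from free mixed complexes on generators of degrees $0,2,\ldots,2r-2$. Every map from this fiber to $M$ is zero. Thus $e\colon\C\to M$ factors through $\C[2r]$. Tensor with the mixed complex of $U$ and apply the K\"unneth theorem.
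\end{proof}

\subsection{Changing the ground field}

For $a\ge2$, let $\cM^a$ be the algebra of matrices $(x_{uv})_{u,v\ge1}$ with $x_{uv}=O((uv)^{-a})$. For a unital $\C$-algebra $L$, the formula
\[
 l_0x_0\otimes\cdots\otimes l_nx_n\longmapsto\tr(x_0\cdots x_n)\,l_0\otimes\cdots\otimes l_n
\]
defines a \emph{trace} from the cyclic theories of $L\otimes\cM^a$ over $\Q$ to those of $L$ over $\C$. We show that its kernel is harmless. The proof expresses infinite sums as homology classes of $\Z^k$. It is suggested by the crossed product computations of Corti\~nas \cite{Cor} and by the use of geometric series in the analytic rings of Clausen and Scholze.

\begin{lemma}\label{lem:summation}
Given $n\in\Z$ and $p>0$, the following holds for all large $a$. If a class in $HC_n^\Q(U;\cB\otimes\cM^a:\cS_p\otimes\cM^a)$ has trace zero in $HC_n^\C(U;\cB:\cS_p)$, then its image in $HC_n^\Q(U;\cB:\cS_p)$, under the action on the tensor product Hilbert space, is zero.
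\end{lemma}

\begin{proof}
Let $G=\Z^k$ and $a>k+1$. Let $\cM_k^a$ be the algebra of functions $x\colon G\to\cM^a$ with $x(g)_{uv}=O(((1+|g|)uv)^{-a})$. Put $C=\ell^\infty(G)$, and let $\cP\subseteq C$ consist of the functions with finitely many values, all in $\Q(\sqrt{-1})$. This ring is a directed union of finite products of number fields, so every $\cP$-module is flat.

We regard these objects as systems, in which $a$ may be decreased and $k$ may be increased by extension by zero. A system $M_k^a$ of abelian groups is \emph{negligible} if for each $k$ there is $k'\ge k$ such that, for every $a$, the map $M_k^{a'}\to M_{k'}^a$ vanishes for large $a'$. Negligible systems are closed under subobjects, quotients and extensions. Call a map an \emph{equivalence} if its kernel and cokernel are negligible. The five lemma and the comparison theorem for first quadrant spectral sequences apply to equivalences.

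We use one criterion for systems of $G$-modules. Let $\sigma$ be the shift in the new coordinate $t$ of $\Z^{k+1}$, and let $\iota$ be the transition map. Suppose that for each $k$ and $a$, and for large $a'$, there is a $\Z^k$-equivariant map
\begin{equation}\label{eq:telescope}
 \phi\colon M_k^{a'}\longrightarrow M_{k+1}^a\qquad\text{with}\qquad(1-\sigma)\phi=\iota .
\end{equation}
Then $H_*(G,M)$ is negligible, since $\sigma$ acts trivially on the homology of $\Z^{k+1}$.

Fix $j\ge1$, and abbreviate $\cM=\cM_k^a$. Write $\nu=(u,v)$ for a matrix index. Let $\widehat\cM_j$ be the space of functions of $(g,\nu_1,\ldots,\nu_j)$ that are $O(\prod_l((1+|g|)u_lv_l)^{-a})$.

\smallskip\noindent\emph{Step 1: $\cM^{\otimes_\cP j}\to\cM^{\otimes_Cj}$ is an equivalence on $G$-homology.}
As a $C$-module, $\cM$ is isomorphic to $\ell^\infty(G,\ell^\infty)$. Given $N$ elements, choose for each $g$ an Auerbach basis of an $N$-dimensional space containing their values, with biorthogonal functionals of norm one. This puts the elements in a free direct summand of rank $N$. It follows that $\cM$ is flat over $C$ and that multiplication $\cM^{\otimes_Cj}\to\widehat\cM_j$ is injective.

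By flatness, $\cM^{\otimes_Cj}$ is resolved by the iterated normalized bar complex over $\cP$. Its term of degree zero is $\cM^{\otimes_\cP j}$. Every other term is a finite sum of tensor products of $j$ copies of $\cM$ and at least one copy of
\[
 C/\cP=\mathbb T^G\otimes_\Z\Q,\qquad\mathbb T=\C/\Z[\sqrt{-1}] .
\]
On such a product, define $\phi$ by extending each factor to $t\ge0$, and by zero to $t<0$. Send each $x\in\cM$ to $2^{-t}x(g)$. Send one factor $y\in\mathbb T^G$ to $2^{jt}y(g)$, and extend the other factors constantly. This is $\cP$-multilinear and equivariant. On $t\ge1$ the powers of two cancel, so that $\phi=\sigma\phi$ there. Hence \eqref{eq:telescope} holds, and all terms of positive degree have negligible homology.

\smallskip\noindent\emph{Step 2: $\cM^{\otimes_Cj}\to\widehat\cM_j$ is an equivalence on $G$-homology.}
Let $F_i\subseteq\widehat\cM_j$ consist of the finite sums of products
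\[
 f=x_1(g,\nu_1)\cdots x_i(g,\nu_i)\,y(g,\nu_{i+1},\ldots,\nu_j),\qquad x_l\in\cM,\quad y\in\widehat\cM_{j-i}.
\]
Then $F_0=\widehat\cM_j$ and $F_{j-1}=\cM^{\otimes_Cj}$. Number the indices by distinct integers $0\le|\nu|\le(u+v)^2$, and put $\phi f=f\cdot1_{0\le t\le|\nu_i|}$. Decay in $\nu_i$ gives decay in $t$, which can be distributed among the factors. Thus, with a loss in the exponent $a$, the map $\phi$ preserves both $F_{i-1}$ and $F_i$. Also
\[
 (1-\sigma)\phi f=\iota f-f\cdot1_{t=|\nu_i|+1}.
\]
In the last term $\nu_i$ is determined by $t$, so this variable splits off. For $f\in F_{i-1}$ that term therefore lies in $F_i$. Hence \eqref{eq:telescope} holds on $F_{i-1}/F_i$.

\smallskip\noindent\emph{Step 3: summation over $G$.}
For a decaying sequence $f$ on $\Z$, put $Jf(t)=\sum_{s\le t}f(s)-1_{t\ge0}\sum_sf(s)$. Then $J(1-\sigma)=1$ and $(1-\sigma)Jf=f-1_{t=0}\sum f$, and $J$ loses one power of decay. Apply $J$ in each coordinate to the Koszul complex computing $H_*(G,-)$. We find that summation is an equivalence from $H_*(G,\widehat\cM_j)$ to the space of decaying functions of $(\nu_1,\ldots,\nu_j)$, placed in degree zero. We call this space the completed $j$th tensor power of $\cM^a$.

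\smallskip\noindent\emph{Step 4: the trace is an equivalence.}
For a unital $\C$-algebra $L$, let $Z$ be the kernel of the augmentation of the cyclic module, over $\cP$, of the unital algebra $\cP\oplus(L\otimes\cM_k^a)$. Define a cyclic module $\cX_k^a(L)$ by $\Q[G^{i+1}]\otimes_GZ_i$ in degree $i$. For $k=0$ it receives a map from the cyclic module of $L\otimes\cM^a$ over $\Q$. The trace extends to $\cX_k^a(L)$ by summing over $G$.

The Hochschild homology of $\cX_k^a(L)$ is the hyperhomology of $G$ in the normalized complex of $Z$. That complex is the cone of the usual map from the bar complex of $L\otimes\cM_k^a$ to its Hochschild complex, and its terms are sums of tensor powers. After choosing a $\C$-basis of $L$, Steps 1--3 apply to each term. They identify the hyperhomology, up to equivalence, with the homology of the same cone for $L\otimes\cM^a$, formed over $\C$ with completed tensor powers of $\cM^a$.

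The completed bar complex is contracted by replacing a first factor $l\,e_{uv}$ with $e_{u1}\otimes l\,e_{1v}$. On the completed Hochschild complex, the trace is a homotopy equivalence by the Morita homotopy \cite[Theorem~1.2.4]{Lo}. Both homotopies only move indices, insert the index $1$, or sum over repeated indices, so they are defined on the completions. Thus the trace is an equivalence from the Hochschild homology of $\cX_k^a(L)$ to $HH^\C_*(L)$. The five lemma gives the same statement for cyclic homology, for relative groups, and for the finite homotopy limit over $U$. Consequently, there is $k$ such that, for any $a$, a class of trace zero with sufficiently large exponent dies in $\cX_k^a$.

\smallskip\noindent\emph{Step 5: return to operators.}
If $\cB$ acts on $H$, let $\cB'$ and $\cS_p'$ refer to $H\otimes\ell^2\otimes\ell^2(G)$. The group $G$ acts by translations and $\cB\otimes\cM_k^a$ acts block diagonally. For large $a$ we have $\cS_p\otimes\cM_k^a\subseteq\cS_p'$. The formula
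\[
 (g_0,\ldots,g_i)\otimes x_0\otimes\cdots\otimes x_i\longmapsto g_i^{-1}x_0g_0\otimes g_0^{-1}x_1g_1\otimes\cdots\otimes g_{i-1}^{-1}x_ig_i
\]
maps the relative version of $\cX_k^a$ to the relative cyclic module of $(\cB',\cS_p')$, with tensor products over $\cP$. The latter computes $HC^\Q_*(U;\cB':\cS'_p)$, since $\cP$ is a directed union of separable $\Q$-algebras \cite[Theorem~1.2.13]{Lo}. The composite from $k=0$ is the map in the statement followed by a corner embedding. Morita invariance completes the proof.
\end{proof}

\subsection{Lowering the exponent}

Let $W=\{(z,w)\in V\times\C^d:\sum z_jw_j=1\}$. This smooth affine variety is a bundle of affine spaces over $U$, and $x\mapsto(x,\bar x)$ is a homotopy equivalence $X\to W$. Pulling back to $W$ and restricting to $X$ defines the \emph{index}
\[
 K_1(U;\cB/\cS_p)\longrightarrow K_1(\cO(W)\otimes\cB/\cS_p)\longrightarrow K_1^{\mathrm{top}}(C(X)\otimes\cQ)=K^0(X).
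\]
The Eilenberg swindle gives $K_*(U;\cB)=0$, so the first group is also $K_0(U;\cB:\cS_p)$.

\begin{lemma}\label{lem:lifting}
If $r(\alpha)<p$, then $\alpha$ is the index of a class in $K_1(U;\cB/\cS_p)$.
\end{lemma}

\begin{proof}
Pull the structure sheaf of the diagonal of $Y$ back to $U\times W$, with coordinates $\lambda$ and $(z,w)$. It is supported where $\lambda=tz$ for some $t\ne0$, and there $t=\sum\lambda_jw_j$. Multiplication by $t$ is an automorphism of this perfect complex, and gives a class $u\in K_1(U;\cO(W))$. Its image in $K^1(X\times X)$ is the product of the Thom class of $X\times_YX$ with the generator along the circle. This is the class of the diagonal of $X$, and slant product with it is an isomorphism $K_1(X)\to K^0(X)$.

The class in $K_1(X)$ corresponding to $\alpha$ is represented by the positive spectral projection $P$ of a Dirac type operator \cite{BaD}. Let $R=P\Psi^0P$ and $\cJ=P\Psi^{-1}P$, where $\Psi^j$ denotes the pseudodifferential operators of order $j$. Toeplitz operators give a homomorphism $\cO(W)\to R/\cJ$. The boundary of the image of $u$ is a class $\xi\in K_0(U;R:\cJ)$ of index $\alpha$.

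Choose $a$ as in Lemma~\ref{lem:summation}, with $n=-2$. By Weyl's law, $\cJ^N\subseteq\cM^a$ for large $N$, in an eigenbasis of the Dirac operator. By (K1), the periodic Chern character of $\xi$ is an element
\[
 x\in HP_0^\Q(U;R:\cJ)=HP_0^\Q(U;\cJ^N).
\]
We compute its trace in $H^{\mathrm{ev}}(U,\C)=H^{\mathrm{ev}}(W,\C)$. Since $K_0$ of rings satisfies excision and is invariant under nilpotent extensions, the pullback of $\xi$ to $W$ is represented by an idempotent matrix $\varepsilon$ over the unitization of $\cO(W)\otimes\cJ^N$. The trace of $x$ is then given by the Chern--Weil forms $\tr\varepsilon(d\varepsilon)^{2k}$, with the scalar part subtracted when $k=0$. Its component of degree $2k$ is therefore a nonzero constant times $\ch_k(\alpha)$.

Put $r=r(\alpha)$. By (K4), the trace of $x$ vanishes in $HC^\C_{-2-2r}(U)$. By Lemma~\ref{lem:vanishing}, its image vanishes in $HC_{-2}^\C(U;\cB:\cS_p)$. Represent $R$ by $b\mapsto e\otimes b$, which does not change the index. Lemma~\ref{lem:summation} now shows that the image of $x$ in $HC^\Q_{-2}(U;\cB:\cS_p)$ is zero. The exact sequence
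\[
 HC_{-1}\longrightarrow HN_0\longrightarrow HP_0\longrightarrow HC_{-2}
\]
provides $y\in HN_0^\Q(U;\cB:\cS_p)$ lifting the image of $x$.

Choose $s>\max(p,d)$ with $\cJ\subseteq\cS_s$. By Lemma~\ref{lem:vanishing}, $HC_{-1}^\Q(U;\cB:\cS_s)=0$. Hence $y$ and $\ch(\xi)$ have the same image in $HN_0^\Q(U;\cB:\cS_s)$. The ideal $\cS_s/\cS_p$ is nilpotent, so by (K1) the square comparing $K$ and $HN^\Q$ for the exponents $p$ and $s$ is homotopy cartesian. Thus the image of $\xi$ lifts to $K_0(U;\cB:\cS_p)$.
\end{proof}

\begin{proposition}\label{prop:complex}
If $r(\alpha)<p$, there are Hilbert spaces $H_0,\ldots,H_{m+1}$ and elements $\delta^i\in A\otimes\cB(H_i,H_{i+1})$ with $\delta^{i+1}\delta^i\in A\otimes\cS_p$ that have the following properties. Modulo $\cS_p$, the complex is contractible over each $A[z_j^{-1}]$. Its index on $X$ differs from $\alpha$ by an integer.
\end{proposition}

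\begin{proof}
Apply the boundary map of (K3) to the class in Lemma~\ref{lem:lifting}. We obtain a perfect complex $E$ over $A\otimes\cB/\cS_p$, exact away from the vertex. Its class in $K_0(A\otimes\cB/\cS_p)$ is zero, so we may take its terms to be free. The boundary map is compatible with that of the pair $(V\cap\overline{\mathbb B}_d,X)$ with coefficients in $\cQ$. For this pair, the class of a free complex that is contractible on $X$ is the boundary of its index. Since the cone is contractible, the kernel of the boundary is $\Z\subseteq K^0(X)$. Thus, after a shift to fix the sign, $\Ind E-\alpha\in\Z$.

By adding a zero term and making an even shift, we may assume that $E$ lies in degrees $0,\ldots,l$. Suppose that $l>m+1$, and choose linear forms $x_0,\ldots,x_m$ with no common zero on $Y$. Let $K_N$ be the Koszul complex of $x_0^N,\ldots,x_m^N$ tensored with $E^l$, in degrees $l-m-1,\ldots,l$. The map
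\[
 \varinjlim_N\Hom(K_N,E)\longrightarrow\Hom(E^l[-l],E)
\]
is surjective. Its kernel is built from localizations of the right side at products of the $x_j$, and so is exact. Hence the identity of $E^l$ extends to a chain map $K_N\to E$ for some $N$. Take the cone and cancel the two copies of $E^l$. The result lies in degrees $0,\ldots,l-1$. Its index is unchanged modulo $\Z$, since $K_N$ lifts to a complex that is exact on $X$. Repeat until $l=m+1$, and lift the coefficients to $\cB$.
\end{proof}

\section{Almost invariant subspaces and the threshold}\label{sec:subspaces}

We now convert the complex of Proposition~\ref{prop:complex} into a tuple. We introduce a weighted double complex, establish a gap for one of its differentials, and compute the class of the range of that differential. The main theorem and its consequences follow at the end of the section. Constants $C$ and $\kappa>0$ are independent of the parameter $h$ introduced below, whereas compact remainders may depend on it.

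\subsection{The weighted complex}

For $0\le q\le m$, let $\cN^q$ be the space of square integrable tangential $(0,q)$-forms on $X$. The generator $N$ of the circle action splits it into \emph{levels}
\[
 \cN^q=\bigoplus_{n\in\Z}L^2(Y,\Lambda^{0,q}\otimes\cO(n)),
\]
and each $z_j$ raises the level by one. Let $\db$ be the tangential Cauchy--Riemann operator and $\Box$ its Laplacian. The operator $\Delta=\Box+N^2$ is elliptic, has scalar principal symbol, and commutes with $\db$ and $N$.

Let $\Pi_+$ and $\Pi_-$ be the projections onto $\cH_+=\ker\Box\cap\cN^0$ and $\cH_-=\ker\Box\cap\cN^m$. The Bochner--Kodaira inequality and Serre duality give $n_0$ with the following properties \cite[Chapter~1]{MM}. On levels $n\ge n_0$ the kernel of $\Box$ lies in $\cH_+$ and equals $A_n$. On levels $n\le-n_0$ it lies in $\cH_-$. On all these levels the nonzero eigenvalues are at least $\kappa|n|$. Consequently,
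\begin{equation}\label{eq:subelliptic}
 \Delta\le C(1+\Box)^2\qquad\text{on }(\cH_+\oplus\cH_-)^\perp .
\end{equation}
In particular, $\db$ has closed range and a compact partial inverse. Since $[\db,f]$ is bounded for smooth $f$, the commutators $[\Pi_\pm,f]$ are compact. The submodule $\cH_+$ and the quotient module $\cH_-$ are thus graded, essentially normal, exact solutions with essential spectrum in $X$.

We adjust the two ends of the complex. Contractibility gives an integer $k$ and operator-valued polynomials $\beta_j,\beta_j'$ with
\begin{equation}\label{eq:ends}
 \beta_j\delta^0=z_j^k+K_j,\qquad\delta^m\beta_j'=z_j^k+K_j',\qquad K_j,K_j'\in A\otimes\cS_p .
\end{equation}
Enlarge $n_0$ so that $\sum_jz_j^{*k}z_j^k$ is bounded below on the levels $n\le-n_0$ of $\cH_-$, and $\sum_jz_j^kz_j^{*k}$ is bounded below on the levels $n\ge n_0$ of $\cH_+$.

Given a projection $E$ of finite rank on $H_0$, replace $\delta^0$ by $(\delta^0,E)\colon H_0\to H_1\oplus EH_0$, and extend $\delta^1$ by zero. We may then replace $K_j$ by $K_j(1-E)$. The dual modification enlarges $H_m$. In this way we make the coefficients of $K_j$ and $K_j'$ as small in norm as we please. In particular, $\delta^0$ and $\delta^{m*}$ become bounded below on $X$. Apply \eqref{eq:ends} on $\cH_-\otimes H_0$, and absorb the part of $K_j$ acting on levels $n\le-n_0$. Since $\cH_-$ is finite dimensional above these levels, we get
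\begin{equation}\label{eq:injective}
 \|1_{N\le-n_0}x\|\le C\|\Pi_-\delta^0x\|+\|Kx\|\qquad(x\in\cH_-\otimes H_0)
\end{equation}
with $K\in\cS_p$. Finally, add a finite dimensional summand with zero differentials to $H_1$ or $H_2$, so that the index on $X$ is exactly $\alpha$.

Fix an integer $s\ge1$ with $(1+\Delta)^{-s}\in\cS_p$. For $0<h\le1$, put
\[
 c=h^{-1/2},\qquad\theta=(1+h^2\Delta)^{-s}.
\]
For a smooth bundle map $f$ and an integer $t$ we have
\begin{equation}\label{eq:conjugation}
 \theta^tf\theta^{-t}=f+O(h)
\end{equation}
in operator norm. Indeed, with $\Lambda=1+h^2\Delta$ and $l\ge0$,
\[
 \Lambda^lf\Lambda^{-l}=\sum_j\binom lj h^{2j}(\operatorname{ad}_\Delta^jf)\Lambda^{-j}.
\]
The operator $\operatorname{ad}^j_\Delta f$ has order at most $j$, so the $j$th term is $O(h^j)$. Negative powers follow by taking adjoints.

Put $\cD^l=\bigoplus_{q+i=l}\cN^q\otimes H_i$. Let $w_h$ act on the summands with index $i$ by $c^i\theta^{\epsilon_i}$, where
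\[
 (\epsilon_0,\epsilon_1,\epsilon_2,\ldots,\epsilon_m,\epsilon_{m+1})=(0,0,1,\ldots,m-1,m-1).
\]
Define
\[
 z_h=w_hzw_h^{-1},\qquad\delta_h=(-1)^qw_h\delta w_h^{-1},\qquad D=\db+\delta_h .
\]
By \eqref{eq:conjugation}, $z_h=z+O(h)$, and up to sign
\begin{equation}\label{eq:arrows}
 \delta_h^i=c\,(\delta^i+O(h))\,\theta_i=c\,\theta_i\,(\delta^i+O(h)),\qquad
 \theta_i=\begin{cases}1,&i=0,m,\\ \theta,&0<i<m.\end{cases}
\end{equation}
The operator $D$ is closed on the domain of $\db$. The tuple $z_h$ is an exact solution that preserves this domain and commutes with $D$. Since $m\ge2$, any two consecutive arrows include a factor $\theta$. Thus $\delta_h^2$ is a finite sum of tensor products of two $\cS_p$ operators, and
\begin{equation}\label{eq:square}
 D^2=\delta_h^2\in\cS_p .
\end{equation}

\subsection{The gap}

The first and last arrows were left without a factor $\theta$ so that they control $\cH_-$ and $\cH_+$ at high levels. Put $\chi=\chi_0(hN)$, where $0\le\chi_0\le1$ is Lipschitz, vanishes on $[-\frac12,\frac12]$, and equals one outside $[-1,1]$.

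\begin{lemma}\label{lem:basic}
For small $h$ there is a compact operator $K$ such that every $v\in\cD^{m+1}$ in the domains of $D$ and $D^*$ satisfies
\begin{equation}\label{eq:basic}
 \|v\|^2\le2\|\chi\Pi_-v\|^2+Ch\bigl(\|Dv\|^2+\|D^*v\|^2\bigr)+\|Kv\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $v=(v_1,\ldots,v_{m+1})$ with $v_i\in\cN^{m+1-i}\otimes H_i$. Let $\rho$ act by $\theta$ for $i\le m$ and by $1$ for $i=m+1$. As quadratic forms,
\[
 \|Dv\|^2+\|D^*v\|^2=\langle\Box v,v\rangle+\|\delta_hv\|^2+\|\delta_h^*v\|^2+2\operatorname{Re}\langle(\db^*\delta_h+\delta_h\db^*)v,v\rangle .
\]
Up to signs, the operator in the last term is $w_h[\db^*,\delta]w_h^{-1}$, and $[\db^*,\delta]$ is a smooth bundle map. By \eqref{eq:conjugation}, this term is bounded in absolute value by $Cc\|\rho v\|\|v\|$.

The complex is Fredholm on the compact set $X$. Hence there are projections $E_i$ of finite rank such that $\delta^*\delta+\delta\delta^*\ge\kappa-CE_i$ on $H_i$ at every point of $X$. We may take $E_{m+1}=0$. Use \eqref{eq:arrows}, and for $i=1,m$ first multiply the term containing an end arrow by the contraction $\theta$. For small $h$ this gives
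\[
 \|\delta_hv\|^2+\|\delta_h^*v\|^2\ge\kappa c^2\|\rho v\|^2-Cc^2\sum_i\|E_i\theta v_i\|^2 .
\]
Each $E_i\theta$ is compact. Absorbing the mixed term, we find that $\|Dv\|^2+\|D^*v\|^2$ dominates the form of $\Box+\kappa c^2\rho^2-C$, up to a compact form.

Where $\Delta\le h^{-2}$ we have $\rho\ge2^{-s}$. On the summand $i=m+1$, which contains $\cH_+$, we have $\rho=1$. On the remaining part, \eqref{eq:subelliptic} gives $\Box\ge\kappa/h$, except on the levels $|n|>1/h$ of $\cH_-$. Since $c^2=1/h$, we conclude that $\Box+\kappa c^2\rho^2\ge\kappa'h^{-1}(1-\chi^2\Pi_-)$. This proves \eqref{eq:basic} for small $h$.
\end{proof}

Let $b=b_h$ denote $D\colon\cD^m\to\cD^{m+1}$.

\begin{lemma}\label{lem:gap}
There is $\varepsilon>0$ such that $b\,1_{[0,\varepsilon c]}(|b|)\in\cS_p$ for all small $h$.
\end{lemma}

\begin{proof}
Let $u$ lie in the indicated spectral subspace and put $v=bu$. Then $\|D^*v\|\le\varepsilon c\|v\|$ and $Dv=\delta_h^2u$. It remains to control the first term on the right of \eqref{eq:basic}.

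Put $x=1_{N\le-n_0}\Pi_-u\in\cH_-\otimes H_0$. The range of $\db$ is invariant under $z$, so $\Pi_-v=\Pi_-\delta_h\Pi_-u$. Since $\delta_h^0=\pm c\,\delta^0$, inequality \eqref{eq:injective} gives
\[
 c\|x\|\le C\|v\|+\|K'u\|,\qquad K'\in\cS_p .
\]
The polynomial $\delta^0$ changes levels by a bounded amount, so $\chi\Pi_-v=\chi\Pi_-\delta_hx$ for small $h$. Also $\db\chi^2x=0$, as $x$ has top form degree. Therefore
\[
 \|\chi\Pi_-v\|^2=\langle\chi^2x,D^*v\rangle+\langle[\chi^2\Pi_-,\delta_h]x,v\rangle .
\]
We have $[\chi^2,z_j]=O(h)$, while $[\Pi_-,z_j]$ is compact and $\chi\to0$ strongly. Hence $\|[\chi^2\Pi_-,\delta^0]\|\to0$ as $h\to0$, and
\[
 \|\chi\Pi_-v\|^2\le(\varepsilon+o(1))\bigl(C\|v\|+\|K'u\|\bigr)\|v\| .
\]
Insert this in \eqref{eq:basic}, and approximate the operator $K$ there by an operator $K_0$ of finite rank. Choosing $\varepsilon$ and then $h$ small, we can absorb the multiples of $\|v\|^2$. The result is
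\[
 \|bu\|^2\le C\bigl(\|K'u\|^2+\|\delta_h^2u\|^2+\|K_0bu\|^2\bigr).
\]
On our spectral subspace, all three operators on the right belong to $\cS_p$.
\end{proof}

Let $P_h=1_{(\varepsilon c,\infty)}(|b^*|)$, let $M_h$ be its range, and let $T_h$ be the compression of $z_h$ to $M_h$. There is an operator $\Gamma_h$ with
\begin{equation}\label{eq:inverse}
 b\,\Gamma_h=P_h,\qquad\|\Gamma_h\|\le(\varepsilon c)^{-1},\qquad\text{and we have}\qquad(1-P_h)b\in\cS_p .
\end{equation}

\begin{lemma}\label{lem:solution}
For small $h$, the tuple $T_h$ is a solution modulo $\cS_p$ that satisfies the hypothesis of Lemma~\ref{lem:diagonal}.
\end{lemma}

\begin{proof}
If $f$ is bounded and preserves the domain of $b$, then \eqref{eq:inverse} gives
\[
 (1-P_h)fP_h\equiv(1-P_h)[f,b]\,\Gamma_h\pmod{\cS_p}.
\]
For an entry $f$ of $z_h$ the commutator vanishes. Thus $M_h$ is invariant modulo $\cS_p$, and $T_h$ is a solution modulo $\cS_p$.

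For $f=z_j$ or $\bar z_j$, the commutator $[f,\db]$ is bounded, and $[f,\delta_h]=O(ch)$ by \eqref{eq:conjugation} and \eqref{eq:arrows}. Hence $\|[P_h,z_j]\|_{\ess}=O(h^{1/2})$. The tuple $z$ is normal with spectrum $X$, and $z_h=z+O(h)$. It follows that $\|q(T_h)\|_{\ess}=O(h^{1/2})$.

Fix a small $h_0$. For $0<h\le h_0$, the operator $g=w_hw_{h_0}^{-1}$ is bounded, invertible, and norm continuous in $h$. It intertwines $z_{h_0}$ with $z_h$, and $b_{h_0}$ with $b_h$. By \eqref{eq:inverse}, both $(1-P_h)gP_{h_0}$ and $(1-P_{h_0})g^{-1}P_h$ are compact. Let $a_h$ be the positive part of $g|_{M_{h_0}}$. Then $a_h$ is a continuous path of invertible operators. In the Calkin category, the isometric part is a unitary equivalence between $a_hT_{h_0}a_h^{-1}$ and $T_h$. Letting $h\to0$ gives the required path.
\end{proof}

\subsection{Identifying the class}

\begin{lemma}\label{lem:class}
For small $h$ we have $[T_h]=(-1)^{m+1}\alpha$.
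\end{lemma}

\begin{proof}
Let $\cW^l\subseteq\cD^l$ be the domain of $D$, with the graph norm and the action of $z_h$. By \eqref{eq:square}, and since $\delta_h^2$ commutes with $\db$, these spaces form a complex $\cW$ of $A$-modules in the Calkin category. We work in this category, and use subscripts to restrict the levels. Consider the subcomplexes
\[
 \cL=(\cW^0\to\cdots\to\cW^m\to M_h),\qquad\cL'=(\cH_+)_{\ge n_0}\otimes H_\bullet .
\]

The action on $\cW^l$ extends to $C^\infty(X)$ by $f\mapsto w_hfw_h^{-1}$. Its Koszul complexes are therefore exact off $X$, and $[\cW^l]=0$ by (C2). Thus $[\cL]=(-1)^{m+1}[T_h]$.

Each term of $\cL'$ is the tensor product of $H_i$ with a graded, essentially normal completion of $A_{\ge n_0}$. By Lemma~\ref{lem:graded}, for small $\lambda$ evaluation at $\lambda$ makes $\sR_\lambda\otimes_A\cL'^i$ a resolution of $H_i$. For large $\lambda$ this complex is exact. Evaluation intertwines the differential of $\cL'$ with $\delta(\lambda)$, so (C2) gives $[\cL']=\alpha$.

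Next, $\cL'\subseteq\cL$. Only degree $m+1$ needs attention. For small $h$, the row of the $k$th powers of the entries of $z_h$ has a graded right inverse $(R_j)$ on $(\cH_+)_{\ge n_0}$, with a bound independent of $h$. By \eqref{eq:ends},
\[
 \delta^m(z_h)\sum_j\beta_j'(z_h)R_j=1+\sum_jK_j'(z_h)R_j .
\]
The last sum has norm less than one, and its component in levels below $n_0$ is compact. Hence the inclusion of $\cL'^{m+1}$ factors through $b$, as required.

By (C1), it remains to prove that the Koszul complex of $z-\lambda$ on $\cL''=\cL/\cL'$ is contractible for every $\lambda\ne0$. It suffices to show that each $z_j^{2n_0}$ is null homotopic on $\cL''$, since $z_j-\lambda_j$ is then a homotopy equivalence whenever $\lambda_j\ne0$.

Filter $\cW$ by the index $i$. The differential on the graded pieces is $\db$, whose cohomology was described above. It follows that $\cW_{\ge n_0}/\cL'$ is contractible, and that
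\[
 \Pi_-\colon\cW/\cW_{>-n_0}\longrightarrow(\cH_-)_{\le-n_0}\otimes H_{\bullet-m}
\]
is a homotopy equivalence. The target lies in degrees at least $m$. The last differential of $\cL''$ is split surjective, so $\cL''$ is homotopy equivalent to its subcomplex ending with the kernel in degree $m$. On that kernel, the displayed map vanishes by \eqref{eq:injective}. Thus the inclusion $\cL''\to\cW/\cL'$ factors up to homotopy through $\cW_{>-n_0}/\cL'$. After multiplication by $z_j^{2n_0}$ it factors through $\cW_{\ge n_0}/\cL'$, and is null homotopic. Finally, the projection onto $M_h$ makes $\cL''$ a retract of the complex $\cW/\cL'$. Hence $z_j^{2n_0}$ is null homotopic on $\cL''$ itself.
\end{proof}

We can now assemble the main result.

\begin{thmA}
Let $T$ be an essentially normal tuple with essential spectrum $X$, and let $p>0$. Then $T$ has a compact perturbation that is a solution modulo $\cS_p$ if and only if $p>r([T])$.
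\end{thmA}

\begin{proof}
Put $r=r([T])$. If $p\le r$, then $r\ge1$, and a solution modulo $\cS_p$ is also a solution modulo $\cS_r$. Proposition~\ref{prop:necessity} excludes such a solution in the class $[T]$.

If $p>r$, apply Proposition~\ref{prop:complex} to $\alpha=(-1)^{m+1}[T]$. Lemmas~\ref{lem:solution}, \ref{lem:class} and~\ref{lem:diagonal} give an essentially normal solution modulo $\cS_p$ with class $[T]$ and essential spectrum in $X$. Add the coordinate multipliers on $L^2(X)$, so that the essential spectrum is all of $X$. By (C3) and \cite{BDF}, the resulting tuple is unitarily equivalent to a compact perturbation of $T$.
\end{proof}

We finish by comparing these solutions with exact ones. Let $K_{\mathrm{alg}}\subseteq K^0(Y)$ be the subgroup generated by algebraic vector bundles. The next proposition combines the Arveson--Douglas theorem with the coherence of Koszul homology.

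\begin{proposition}\label{prop:exact}
An essentially normal tuple $T$ with essential spectrum $X$ is a compact perturbation of an exact solution if and only if $[T]\in\pi^*K_{\mathrm{alg}}$.
\end{proposition}

\begin{proof}
Let $E$ be an algebraic vector bundle on $Y$. For large $l$, the module $\bigoplus_{n\ge l}H^0(Y,E(n))$ is generated in one degree, so it is a homogeneous quotient of a free module. Its Drury--Arveson completion is essentially normal by \cite[Theorem~A]{BD}, and has class $\pi^*[E]$ by Lemma~\ref{lem:graded}. The exact solution $L^2(X)/\cH_+$ is essentially normal and has class $-1$. Every element of $K_{\mathrm{alg}}$ has the form $[E]-k[\cO(n)]$ with $k\ge0$, and $\pi^*\cO(n)$ is trivial. Direct sums and \cite{BDF} now prove sufficiency.

Conversely, suppose that $T$ is exact. On a small ball about $0$, the Koszul complex of $T-\lambda$ is a holomorphic Fredholm complex. Its homology sheaves are therefore coherent \cite{EP}, and they are annihilated by $I$. Away from $0$ they are the homology sheaves of $\sR_\lambda\otimes_AT$, since both complexes are obtained by tensoring $T$ with a resolution of the diagonal. By (C2), $[T]$ is their alternating sum on a small copy of $X$.

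Pull these sheaves back to the blowup of the vertex, which is the smooth total space of $\cO(-1)$ over $Y$. A neighborhood of the zero section retracts onto it. The topological class of each sheaf is thus the pullback of the class of its derived restriction to $Y$. That restriction is algebraic by Serre's GAGA theorem.
\end{proof}

\begin{corollary}\label{cor:hodge}
The following statements are equivalent.
\begin{enumerate}
\item Every rational Hodge class on $Y$ is algebraic.
\item Whenever $T$ is an essentially normal solution modulo the trace class, with essential spectrum $X$ and $[T]\in\pi^*K^0(Y)$, some finite multiple $T\oplus\cdots\oplus T$ is a compact perturbation of an exact solution.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\omega$ be the hyperplane class. The kernel of $\pi^*$ on rational cohomology consists of the multiples of $\omega$. Also, $\ch(K_{\mathrm{alg}})$ spans the algebraic classes.

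Assume (1), and let $[T]=\pi^*\beta$ be as in (2). By Theorem~A, the primitive part of $\ch(\beta)$ consists of Hodge classes, and so is algebraic. A positive multiple of $[T]$ then lies in $\pi^*K_{\mathrm{alg}}$, and Proposition~\ref{prop:exact} applies.

Assume (2), and let $\gamma$ be a Hodge class of degree $2k$. By the Lefschetz decomposition and induction on $k$, we may suppose that $\gamma$ is primitive and $2k\le m$. Choose $\beta\in K^0(Y)$ whose Chern character is a positive multiple of $\gamma$. Theorem~A gives a tuple as in (2) with class $\pi^*\beta$. By (2) and Proposition~\ref{prop:exact}, we have $\gamma=\gamma_1+\omega\gamma_2$ with $\gamma_1$ algebraic. Multiplication by $\omega$ is injective in degree $2k-2$, so $\gamma_2$ is a Hodge class. It is algebraic by induction.
\end{proof}

\begin{corollary}
Let $Y\subseteq\mathbb P^4$ be a very general hypersurface of degree $125$. There is an essentially normal $5$-tuple with essential spectrum $X$ and class in $\pi^*K^0(Y)$ that has, for each $p>0$, a compact perturbation that is a solution modulo $\cS_p$, but no compact perturbation that is an exact solution.
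\end{corollary}

\begin{proof}
The cohomology of $Y$ is torsion free, and is $\Z$ in each of the degrees $0,2,4,6$. Hence there is $\beta\in K^0(Y)$, trivial on the $3$-skeleton, such that $c_2(\beta)$ generates $H^4(Y,\Z)$. Koll\'ar proved that every curve on $Y$ has degree divisible by $5$ \cite{Ko}, so $\beta\notin K_{\mathrm{alg}}$.

The kernel of $\pi^*$ is $(1-[\cO(1)])K^0(Y)$. The group $K^0(Y)$ is generated by $1$, $[\cO(1)]$, $\beta$ and the class of a point, and $(1-[\cO(1)])\beta$ is a multiple of the class of a point. Thus $\ker\pi^*\subseteq K_{\mathrm{alg}}$, and $\pi^*\beta\notin\pi^*K_{\mathrm{alg}}$. Since $r(\pi^*\beta)=0$, Theorem~A and Proposition~\ref{prop:exact} apply to any tuple with this class.
\end{proof}

\end{document}
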